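# Proper conformal minimal embeddings of all open surfaces in $\mathbb R^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every open Riemann surface admits a proper conformal minimal embedding into $\mathbb R^4$, as conjectured by Alarcón and Forstnerič. The same holds for nonorientable conformal surfaces. The dimension is optimal.

## 1. Introduction

An *open conformal surface* is a connected noncompact surface without boundary, orientable or not, with a conformal structure. A conformal immersion is minimal exactly when it is harmonic.

**Theorem.** *Every open conformal surface $M$ admits a proper conformal minimal embedding into $\mathbb R^4$.*

For Riemann surfaces this was asked in [3, Problem 1.3] and conjectured in [2, Conjecture 1.2]. The best previous results were the following.

* Alarcón, Forstnerič and López obtained proper conformal minimal embeddings in $\mathbb R^5$, and proper immersions with double points in $\mathbb R^4$ [3, 4].
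* Alarcón and López obtained proper *harmonic* embeddings, not required to be conformal, of all open Riemann surfaces in $\mathbb R^4$ [6]. They left the nonorientable harmonic case open. Our theorem settles that case too.
* Proper minimal embeddings in $\mathbb R^4$ were known for particular conformal structures, mostly as complex curves. These include circled domains [10], certain bordered surfaces [9], some structure on each orientable topological type [5], and a Möbius strip [4].

The dimension cannot be lowered: the disc has no proper conformal minimal embedding in $\mathbb R^3$ [13]. We make no claim about Forster's conjecture on holomorphic embeddings in $\mathbb C^2$.

**Method.** We start from two devices used by Xie and Ma [15] for stationary surfaces in $\mathbb R^4_1$. They attack self-intersections by keeping two coordinates fixed and applying a complex rotation to the differentials of the other two. They also solve period conditions by showing that the period map is a submersion. Here the angle of rotation becomes a holomorphic function, as in the variable López–Ros deformation [11, 14, 1], and the plane of rotation varies over the surface. Controlling embeddedness by a projection that is injective on part of the surface is inspired by [9] and [6].

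We first embed $M$ smoothly, as a union of minimal discs and graphs over plane sectors. Each graph lies in its own *wedge*, the product of the sector with a plane, and the wedge meets nothing else. The two coordinates along that plane can therefore be changed at will. This permits Runge approximation, provided the other two coordinates are harmonic. To make them harmonic, we subdivide a wedge into many thin, slightly tilted wedges, which remain disjoint by convexity.

**Standard tools.** Besides elliptic $L^p$ estimates we use the following. A compact set has *no holes* if its complement has no relatively compact component.

* On a compact set without holes in an open Riemann surface, continuous functions that are holomorphic in the interior are uniform limits of global holomorphic functions, with interpolation at finitely many points [7].
* Functions harmonic near a compact set without holes in an open conformal surface are approximable there, with derivatives, by global harmonic functions [12].
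* The $\bar\partial$-equation is solvable in every holomorphic vector bundle over an open Riemann surface [8].
* A $C^1$ map of Banach spaces is open at any point where its differential is onto.

The letters $c,C$ denote positive constants that may change from line to line.

## 2. Wedges

Write points of $\mathbb R^4$ as $(Z,u)$, with $Z=(y_0,y_1,v)$. For $p=(p_1,p_2)\in\mathbb R^2$ put
$$\ell_p=y_0+p_1y_1+p_2v .$$

A *chain* is a sequence of points of $\mathbb R^2$ tending to $0$, whose first coordinates strictly decrease, and in which the slopes of consecutive segments strictly decrease to $0$. Infinitely many of the segments are marked. A marked segment $[p,p']$, with $p$ on the left, defines a *wedge* and a linear function
$$W=\{\ell_p<0<\ell_{p'}\},\qquad r_W=\frac{\ell_{p'}-\ell_p}{|p'-p|}.$$
Note that $r_W(X)\le|X|$. Let $\pi_W$ be the orthogonal projection with kernel $\{\ell_p=\ell_{p'}=0\}$. Then $\overline W=\pi_W^{-1}(Q_W)$ for a plane sector $Q_W$. Put $W_\infty=\{y_0=0,\ y_1\ge0\}$.

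**(W1)** Distinct wedges are disjoint. Off $\{Z=0\}$, two closed wedges meet only if their segments share an endpoint $p$, and then only within $\{\ell_p=0\}$.

Indeed, an affine function whose signs weakly alternate at four points in strictly convex position vanishes identically.

**(W2)** Off $\{Z=0\}$, no closed wedge meets $W_\infty$. Given $c>0$, all but finitely many wedges satisfy
$$\operatorname{dist}(X,W_\infty)\ge c|X|\ \Longrightarrow\ \operatorname{dist}(X,W)\ge c|X|/2 .$$

For the first claim, on $W_\infty$ we have $\ell_p/p_1=y_1+vp_2/p_1$, and $p_2/p_1$ is positive and strictly increases from left to right. For the second, $\ell_p,\ell_{p'}\to y_0$ and $r_W\to y_1$ along the chain.

## 3. A smooth model

### 3.1. Cutting $M$

A *polygon with $k$ sides* is a closed disc with $k$ boundary points removed. We can cut $M$ into polygons with two or three sides, along an infinite, locally finite family of disjoint proper lines.

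To see this, exhaust $M$ by compact surfaces $M_n$, where $M_0$ is a disc and each step adds a collar and at most one $1$-handle. Suppose that disjoint arcs cut $M_n$ into discs, and that each boundary circle meets a *bud*, a disc bordered by only one arc. Prolong the arcs through the collar, and inside the collar cut a smaller bud from each bud. After an isotopy, the handle is attached to the new buds. Further arcs outside $M_n$ cut the new buds and the handle into discs bordered by at most three arcs, leaving a bud on each boundary circle. In the limit no buds remain.

Now replace each line by two parallel copies. Call the strips between the copies *negative* polygons and the others *positive*. Each line then borders one polygon of each sign.

Choose one end of each line. On the positive polygon, label the half of the side running to this end *bent* and the other half *straight*. On the negative polygon reverse these labels.

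### 3.2. The minimal pieces

For a polygon with $k$ sides choose a closed domain $\Omega\subset\mathbb C\setminus\{0\}$, with coordinate $\zeta$ and with $k$ sides labelled in the same way, such that:

* Each side consists of two smooth rays meeting at a *corner* of interior angle $\pi/2$. The straight ray is a half-line. The bent ray is straight near the corner and near infinity.
* The $2k$ rays have distinct asymptotic directions, so the ends of $\Omega$ are sectors.
* On $\Omega$, $\arg\zeta$ stays in a compact subset of an open interval $J_\Omega\subset(0,\pi/8)$. Each $J_\Omega$ has positive distance from the union of the others.

For example, remove $k-1$ notches from a thin truncated sector. In suitable coordinates, a notch is bounded by the broken line through $+\infty,0,-i,-1-i,-1+i$, continued to infinity with small positive slope, or by its mirror image. Round all vertices except the corners.

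Assign to each line three numbers $0<t_-<t_\circ<t_+$, so that the intervals $[t_-,t_+]$ are disjoint and tend to $0$. The corresponding points $(t,t^2)$ form a chain. Write
$$q(t)=y_0+y_1t+vt^2,\qquad \ell_\pm=q(t_\pm),\qquad \ell_\circ=q(t_\circ).$$
Mark the two segments belonging to each line. Their wedges are
$$W_-=\{\ell_-<0<\ell_\circ\},\qquad W_+=\{\ell_\circ<0<\ell_+\}.$$

On each side of $\Omega$ let $\alpha$ be a positive multiple of arclength from the corner. Take it so small that $\operatorname{Re}\zeta-\alpha\ge\frac12\operatorname{Re}\zeta$ and that $\operatorname{Re}\zeta-\alpha$ increases along the straight ray. Prescribe $Z$ on that side by
$$q(t)=(\operatorname{Re}\zeta-\alpha)(t-t_b)(t-t_\circ)+\alpha(t-t_*)^2. \tag{1}$$
Here $t_b=t_-$ for a positive polygon and $t_b=t_+$ for a negative one. We take $t_*=t_\circ$ on the straight ray and $t_*=t_b$ on the bent ray.

Extend $Z$ harmonically to $\Omega$ with at most linear growth. By Phragmén–Lindelöf, the extension is unique and obeys the maximum principle. In particular $v=\operatorname{Re}\zeta$.

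The data are affine on the straight portions of the boundary. By reflection, $Z$ extends harmonically across the straight rays, over a disc about each corner, and to a truncated open sector slightly wider than each end. Call these sectors *tails*. On a tail, $Z$ is a linear map plus a bounded harmonic map.

The map $y=(y_0,y_1)$ is a combination of finitely many harmonic functions with bounded gradient that depend only on $\Omega$. Its coefficients tend to $0$ with the parameters $t_\pm,t_\circ$. Each line borders only two polygons, so we can take all parameters so small that
$$u_\zeta=-\tfrac i2\sqrt{1+4\,y_\zeta\cdot y_\zeta}$$
defines a harmonic function $u$, with $(Z,u)$ as close to $(0,0,\operatorname{Re}\zeta,\operatorname{Im}\zeta)$ in Lipschitz norm as we wish. Then $(Z,u)$ is a bi-Lipschitz conformal minimal embedding, and $\arg(v+iu)\in J_\Omega$.

For a positive polygon, its *piece* is the image of $\Omega$ under $(Z,u)$. For a negative polygon it is the image under $-(Z,u)$. The pieces are disjoint, and they remain so if each is dilated by its own factor. We dilate $\Omega$ along with its piece.

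Let $t$ be any parameter of the chain. On a positive piece $q(t)\ge0$, with equality only on a ray where $t_*=t$. There the normal derivative is nonzero, by Hopf's lemma, or by (1) at the corner. On a negative piece the signs are reversed. Hence the pieces miss the open wedges, and meet the closed wedges only along the corresponding rays.

### 3.3. Joining the pieces

Number the lines, and give both wedges of the $n$-th line the *threshold* $\rho_W=n$.

Fix a line. At the corner of its positive piece, $\ell_-=\ell_\circ=0<\ell_+$, and $\pi_{W_-}$ is a local diffeomorphism on the surface. Fix a large radius. Once the piece is sufficiently dilated, the disc of that radius about the corner is an almost flat graph over a neighbourhood of the triangle $Q_{W_-}\cap\{r_{W_-}\le\rho_{W_-}\}$. Do the same with $W_+$ at the negative corner, where $\ell_-<0=\ell_\circ=\ell_+$.

Dilate the pieces enough to achieve this, and so that the pieces and discs leave every compact set. We also require both $\ell_-$ and $\ell_+$ to be larger on the positive disc than on the negative disc.

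Come in from infinity along the positive straight ray and continue through its disc. Follow an arc in $\{\ell_\circ=0\}$ to the negative disc, pass through it, and leave along the negative straight ray. By (1) and the last requirement, the arc can be chosen so that $\ell_-$ and $\ell_+$ have negative derivatives along the resulting smooth curve $\sigma$. Thicken the arc to a band transverse to $\{\ell_\circ=0\}$, and extend the pieces smoothly across their bent rays.

The projection $\pi_{W_-}$ maps the positive bent ray, together with the part of $\sigma$ after the positive corner, bijectively onto $\partial Q_{W_-}$. Near this curve the surface is a graph, with bounded gradient on an angular neighbourhood at infinity. Keeping the discs and sufficiently narrow tails, extend it to a smooth graph of bounded gradient over $Q_{W_-}$.

Do the same for $W_+$, using the negative bent ray and the part of $\sigma$ before the negative corner. By cutting off $u$ first, we keep $|u|\le|Z|$.

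Let $S$ be the union of all pieces and graphs. By (W1), (W2) and §3.2, it is a smooth embedded surface missing $W_\infty$. It is closed, because the thresholds tend to infinity. The two graphs of a line form a strip, which pairs bent halves with straight halves just as in $M$.

Push the sides of each $\Omega$ slightly outwards, obtaining a closed domain $\Omega^+$ that contains the discs and tails. We do this so that the sets $\Omega^+$ parametrize disjoint parts of $S$, separated by strips.

The corresponding polygon of $M$ is conformally a closed disc with $k$ disjoint closed boundary arcs or points removed. Choose a point in each removed set. Since $k\le3$, a conformal or anticonformal Riemann map takes a slightly larger open domain around $\Omega^+$ onto the interior of the polygon, sending its ends to the chosen points with the prescribed labelling.

The images of the sets $\Omega^+$ are closed in $M$ and are separated by strips in the same pattern as in $S$. So these maps extend to a diffeomorphism $S\to M$.

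**From now on $M=S$.** The conformal structure is the given one, and $\zeta$ is a conformal coordinate on each $\Omega^+$. Distances $|x-x'|$ and norms of differentials are Euclidean. The Laplacian $\Delta$ is that of a fixed metric in the given conformal class.

### 3.4. Behaviour at infinity

A closed set is *of finite type* if it lies in the union of a compact set and finitely many closed subsectors of tails. A *perturbation* is a smooth map $h:M\to\mathbb R^4$ whose support is of finite type and whose differential tends to $0$ at infinity. Put
$$\|h\|=\sup\big(|h(x)|/|x|+|dh(x)|\big).$$

Let $X:M\to\mathbb R^4$ be smooth and Lipschitz. The *face* of a wedge $W$ is $D_W=X^{-1}(\overline W)$. We say that $X$ *exposes* $W$ if $D_W\neq\emptyset$ and, for some $c>0$,
$$|\pi_WX(x)-\pi_WX(x')|\ge c|x-x'|\quad\text{for all }x',\text{ whenever }\operatorname{dist}(X(x),W)\le c|x|. \tag{2}$$
In that case $\pi_WX:D_W\to Q_W$ is a proper injective local diffeomorphism, hence a diffeomorphism.

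**Lemma 1.** *If $D_W\ne\emptyset$, then $X$ exposes $W$ if and only if both of the following hold.*

*(a) At each point of $D_W$, the map $\pi_WX$ has rank two and takes a value that it takes nowhere else.*

*(b) Outside some compact set, $|\pi_WX(x)|\ge c|x|$, and (2) holds for pairs of points outside that set.*

*Proof.* Necessity is immediate. For sufficiency, take pairs violating (2) with $c\to0$, and pass to a subsequence. If both points stay bounded, this contradicts (a). If exactly one does, it contradicts the growth condition in (b). If neither does, it contradicts the rest of (b). ∎

We also record an elementary estimate. Suppose that $|\pi_WX(x)|\ge c_0|x|$, $\operatorname{dist}(X(x),W)\le c|x|$ and $\operatorname{dist}(X(x'),W)\ge c_0|x'|$. Then
$$|\pi_WX(x)-\pi_WX(x')|\ge\max\{c_0|x'|-c|x|,\ c_0|x|-C|x'|\}. \tag{3}$$
So (2) holds for such pairs when $c$ is small.

**Lemma 2.** *Let $A$ be of finite type.*

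*(a) On $A$ we have $\operatorname{dist}(x,W_\infty)\ge c|x|$.*

*(b) The inclusion exposes every wedge.*

*(c) A perturbation $h$ supported in $A$ has Lipschitz constant at most $C\|h\|$.*

*Proof.* (a) By (1), the linear part of $y_0=q(0)$ has no zero on an end of a piece, hence none on a narrow tail. Also $S\cap W_\infty=\emptyset$.

(b) By symmetry take $W=W_-$. We claim that, outside a compact set, all points with $\operatorname{dist}(x,W)\le c|x|$ lie on the graph over $Q_W$ or on its continuation into the adjacent tails. Together these form a Lipschitz graph over a truncated sector, so the claim, (3) and Lemma 1 give (b). We check the other parts of $S$ in turn.

* On graphs of other lines, $|u|\le|Z|$, and $q$ has a root with $q'\ge0$ in the closure of the union of the other parameter intervals. These conditions define a closed cone. A nonzero quadratic polynomial has at most one real root with $q'\ge0$, so this cone meets $\overline W$ only at $0$.
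* On pieces not adjacent to the line, $\ell_-$ and $\ell_\circ$ have the same sign and modulus at least $c|v|\ge c|x|/2$, by (1) and the maximum principle.
* On the adjacent positive piece, the linear parts show that $\ell_-\ge c|x|$ for large $x$ outside any angular neighbourhood of the bent ray. On the negative piece, $-\ell_\circ\ge c|x|$ for large $x$ outside any angular neighbourhood of the straight ray.
* A point of the graph over $Q_{W_+}$ with $\ell_\circ=o(|x|)$ is within $o(|x|)$ of the positive straight ray, where $\ell_-\ge c|x|$.

(c) Let $x\to\infty$ in a closed subsector of a tail $T$, and let $x'\in S$ satisfy $|x-x'|=o(|x|)$. It suffices to show that eventually $x'\in T$. If $x'$ lies in a piece, the coordinates $(v,u)$ show this. Otherwise $x'$ lies in a face, and by (a) and (W2) we may assume that the face is fixed. Then (2) shows that $x'$ is the point of $T$ with the same projection. ∎

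Finally, lengthen the two marked segments of each line very slightly at their outer endpoints. We still have a chain, $\pi_W$ and $r_W$ are unchanged, and by (2) the enlarged wedges are still exposed. The bent rays, apart from their corners, now lie in open wedges. We call this *the model*.

## 4. Configurations and states

A *configuration* is a chain together with a smooth bi-Lipschitz embedding $X=(Z,u):M\to\mathbb R^4\setminus W_\infty$ that differs from the inclusion by a perturbation and exposes every wedge.

**Lemma 3.** *If $X$ is a configuration, then so are the following.*

*(a) $X+h$, for perturbations $h$ supported in a fixed set $A$ of finite type, with $\|h\|$ small.*

*(b) $X\circ\phi$, for compactly supported diffeomorphisms $\phi$.*

*(c) Any smooth $X'$ that equals $X$ off a compact set $K$, provided that $X'(K)\subset\bigcup\overline W\setminus\{Z=0\}$ and that each $\pi_WX'$ has rank two on $X'^{-1}(\overline W)$.*

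*Proof.* (a) On $A$ we have $\operatorname{dist}(X(x),W_\infty)\ge c|x|$. By Lemma 2(c), this inequality, the bi-Lipschitz bound and the exposure of any finite set of wedges all persist. By (W2), every wedge outside a fixed finite set has distance at least $c|x|$ from $X(x)$ and $(X+h)(x)$ for $x\in A$. These wedges remain exposed by (3) and Lemma 1.

(b) This follows from Lemma 1.

(c) The map $\pi_WX':X'^{-1}(\overline W)\to Q_W$ is a proper local homeomorphism, hence a covering. It has one sheet near infinity, so it is bijective, and Lemma 1 applies. Every point of $K$ lies in a face, so $X'$ is an injective immersion. It agrees with $X$ off a compact set, so it is bi-Lipschitz. ∎

Part (c) puts no bound on the size of the change.

Given thresholds $\rho_W>0$, define
$$U=\operatorname{int}\bigcup_W\big(\overline W\cap\{r_W>\rho_W\}\big),\qquad L=M\setminus X^{-1}(U),\qquad G_W=D_W\cap\{r_W\circ X\ge\rho_W\}.$$
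The closed set $L$ is where we shall require minimality. It contains $D_W\cap\{r_W\circ X\le\rho_W\}$ and no other interior point of $D_W$. By (W2), the closed sets $G_W$ form a locally finite family. The complement of their union lies in $L$.

We say that $X$ is *minimal* on an open set if it is conformal and harmonic there, and $u$ is not constant on any open subset.

In the model, $L$ is a disjoint union of sets $L_\Omega\subset\operatorname{int}\Omega^+$. Each $L_\Omega$ lies in the union of $\Omega$ and its corner discs, and meets the bent rays only inside those discs. The inclusion is therefore minimal near $L_\Omega$ and on the tails.

A *state* is a configuration with thresholds and a finite set of *used* pieces, satisfying (S1)–(S3) below. A neighbourhood is called *wide* if, for each end of each used piece, it contains a truncated sector strictly wider than that end.

* **(S1)** All but finitely many wedges and thresholds are those of the model. For every unused piece, $X(x)=x$ on $\Omega^+$ and $L\cap\Omega^+=L_\Omega$. The remaining part $E$ of $L$ is of finite type.
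* **(S2)** On each closed subsector of a tail whose directions are disjoint from those of the end, $\operatorname{dist}(X(x),\mathbb R^4\setminus U)\ge c|x|$ for large $x$.
* **(S3)** $X$ is minimal on a wide neighbourhood of $E$.

The model is a state, with (S2) following from the linear parts on the tails. We may always declare finitely many more pieces used. All our changes will avoid the sets $\Omega^+$ of unused pieces.

Compactness and (S2) give the following. *If $O$ is a fixed wide neighbourhood of $E$, then after a sufficiently small change as in Lemma 3(a), the new set $E$ still lies in $O$.* So if the new map is minimal on $O$, it is again a state.

## 5. Two analytic lemmas

A *region* is a closed subsurface with piecewise smooth boundary that, outside a compact set, is a finite union of closed subsectors of tails. A region is *around* a set if its interior is a wide neighbourhood of that set. By (S1) and (S2), every wide neighbourhood of $E$ contains a region around $E$.

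Compactify a region $Y$ by adding one point at the end of each sector. Thicken it slightly, and attach a disc in the coordinate $1/\zeta$ at each added point. This places the compactification $\widehat Y$ in a surface $\mathcal R$ with noncompact components, which retracts onto a finite graph $\Gamma\subset Y$. Such a *spine* $\Gamma$ has no holes in $\mathcal R$.

A tuple of real $1$-forms is *conformal* if the squares of their $(1,0)$-parts sum to zero.

**Lemma 4.** *Let $X=(Z,u)$ be a configuration and $Y$ a region. Let $F\subset\operatorname{int}Y$ be a deformation retract of $Y$ consisting of a region with finitely many arcs attached. Assume that $X$ is minimal near that region, and is conformal with $du\ne0$ at each point of the arcs. Let $K\subset Y$ be compact and contain none of the zeros of $du$ in $F$.*

*For every smooth $\mathbb R^3$-valued $f$ supported in $K$, with $\epsilon=\|f\|_{L^4}$ small, there are a smooth map $H:Y\to\mathbb R^3$ and a real $1$-form $\omega$ on a fixed neighbourhood of $F$ such that:*

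1. *$\Delta H=-f$ and $|H|+|dH|\le C\epsilon$.*
2. *$(dZ+dH,\omega)$ is conformal, and $\omega$ has zero periods on a spine $\Gamma\subset F$.*
3. *$|\omega-du|\le C\epsilon$ where $X$ is conformal, and $|\omega-du|\le C(\epsilon+\operatorname{dist}(\cdot,F))$ near the arcs.*
4. *$dH$ and $\omega-du$ tend to $0$ at infinity.*

*The form $\omega$ is harmonic on any open set where $Z+H$ is harmonic.*

*Proof.* The form $du$ is bounded away from zero far out in the tails, so it has finitely many zeros in $F$. Choose $\Gamma$ to avoid them.

Solve $\Delta H=-f$ with zero boundary values on a smooth compact neighbourhood of $\widehat Y$ in $\mathcal R$. The inclusion $W^{2,4}\subset C^1$ gives (1), and $dH=O(|\zeta|^{-2})$ on the tails. By harmonic Runge approximation, global harmonic functions realize all finite harmonic jets at finitely many points. After subtracting such functions, of size $O(\epsilon)$, we may assume that $H_z$ vanishes to order $2k$ at each zero of $u_z$ of order $k$. Here $z$ is a local conformal coordinate.

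Define
$$\omega^{1,0}=u_z\sqrt{-\frac{(Z_z+H_z)\cdot(Z_z+H_z)}{u_z^2}}\;dz .$$
The radicand is $1+O(\epsilon)$ where $X$ is conformal, and is holomorphic at the zeros of $u_z$. We take the principal root. The definition is independent of the coordinate and of its orientation. All assertions now hold except the one about periods.

The variation of $\omega$ at $H=0$ is $-2\operatorname{Re}(g\cdot H_z\,dz)$, where $g=Z_z/u_z$. If $H$ vanishes along an arc of $\Gamma$, this restricts to $\pm\operatorname{Im}g\cdot\partial_\nu H\,ds$. Since $g\cdot g=-1$, we have $\operatorname{Im}g\neq0$. So smooth functions supported near interior points of edges produce arbitrary variations of the periods.

Each such function can be approximated in $C^1$ by a function harmonic near $\Gamma$: cut its Laplacian off to a thin neighbourhood of $\Gamma$, and subtract the solution of the corresponding Poisson equation. Runge approximation then gives global harmonic maps $H_1,\dots,H_l$, with the required vanishing jets, whose period variations form a basis.

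By the implicit function theorem, adding $\sum t_iH_i$ to $H$, for suitable $t_i=O(\epsilon)$, kills the periods. ∎

The next lemma uses the variable complex rotations.

**Lemma 5.** *Consider a state and finitely many wedges $W_j$ with threshold $a$. Write $D_j$, $\pi_j$ and $r_j=r_{W_j}\circ X$ for their data. Let $b>a$, and suppose that the sets $D_j\cap\{r_j\le b+1\}$ avoid the sets $\Omega^+$ of unused pieces. Assume that:*

* *$X$ is minimal near $\partial D_j\cap\{r_j\le b+1\}$;*
* *$\pi_jX$ is harmonic near $D_j\cap\{r_j\le b+1\}$.*

*Then there is a state $X+h+\sum k_j$ in which these thresholds are raised to $b$. Here $h$ is an arbitrarily small perturbation supported in a fixed set of finite type, $k_j$ has compact support in $\operatorname{int}D_j\cap\{r_j>a\}$, and $\pi_jk_j=0$.*

*Proof.* If $M$ is nonorientable, holomorphic objects are taken on the orientation cover, and the deck involution is required to act on them by complex conjugation. Linear problems are solved on the cover and then averaged.

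*The sets.* On $D_j$, away from its vertex, use the coordinates $(s,r_j)$, where $s=-\ell_p/(\ell_{p'}-\ell_p)\in[0,1]$. Take $\eta>0$ small. Choose a thin region $Y$ around $E\cup\bigcup_j(D_j\cap\{r_j\le b\})$ that meets each rectangle $[\eta,1-\eta]\times[a,b+1]$ exactly in its part $r_j\le b+\eta$. Put
$$B_j=[\eta,1-\eta]\times[a+\eta,b+\eta]\subset D_j .$$
Let $N$ be $Y$ with the rectangles $(2\eta,1-2\eta)\times(a+2\eta,b+\eta]$ removed. We may assume that $X$ is minimal near $N$.

Each $C_j=N\cap B_j$ is a U-shaped closed Jordan domain. The sets $N\setminus B_j$ and $B_j\setminus N$ have disjoint closures, and $Y$ has a spine $\Gamma\subset\operatorname{int}N$.

*The rotations.* Choose orthonormal coordinates in which $\pi_jX=(X_1,X_2)$, and a conformal coordinate $z$ on $\operatorname{int}D_j$. Near $C_j$, the holomorphic functions $\psi_\pm=(X_3)_z\pm i(X_4)_z$ satisfy
$$\psi_+\psi_-=P:=-(X_1)_z^2-(X_2)_z^2,$$
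and $P$ is holomorphic near $B_j$. Since $u$ is nonconstant, we may assume $\psi_+\not\equiv0$. Write $\psi_+=f_je^{g_j}$ near $C_j$, where $f_j$ is a polynomial whose zeros are those of $\psi_+$ in $C_j$.

Let $R_j(\tau)\in SO(4,\mathbb C)$ fix the first two components and multiply $\psi_\pm$ by $e^{\pm\tau}$. Replacing $(\psi_+,\psi_-)$ by $(f_j,P/f_j)$ defines a holomorphic null form $\varphi_j$ near $B_j$. It satisfies
$$\pi_j\varphi_j=\partial(\pi_jX)\ \text{ on }B_j,\qquad \partial X=R_j(g_j)\varphi_j\ \text{ on }C_j.$$

*The submersion.* Consider $\mathfrak{so}(4,\mathbb C)$-valued functions that are continuous, and holomorphic in the interior. Let $\xi$ be such a function on $\widehat N$, vanishing at the added points, and let $\xi_j$ be such a function on $B_j$. Near the origin of these real Banach spaces define
$$\Phi(\xi,(\xi_j))=\Big(\big(\log(R_j(-g_j)e^{\xi}R_j(g_j)e^{-\xi_j})|_{C_j}\big)_j,\ \big(\operatorname{Re}\textstyle\oint_\gamma e^\xi\partial X\big)_\gamma\Big),$$
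where $\gamma$ runs through a basis of cycles of $\Gamma$. Then $\Phi(0)=0$, and the differential at $0$ is
$$(\xi,(\xi_j))\mapsto\Big(\big(R_j(-g_j)\xi R_j(g_j)-\xi_j\big)_j,\ \big(\operatorname{Re}\textstyle\oint_\gamma\xi\,\partial X\big)_\gamma\Big).$$
We show that it is onto.

First, its range has finite codimension. Conjugation by $R_j(g_j)$ defines a holomorphic vector bundle near $\widehat Y$. Let $\beta$ be a section over $\bigcup C_j$ that is continuous, and holomorphic in the interior. Let $\chi$ be a smooth function equal to $0$ near the closure of $N\setminus\bigcup B_j$ and to $1$ near the closure of $\bigcup B_j\setminus N$.

Extend the bounded form $\beta\,\bar\partial\chi$ by zero and solve $\bar\partial w=\beta\,\bar\partial\chi$. The solution is continuous. The sections $\chi\beta-w$ on $\widehat N$ and $(\chi-1)\beta-w$ on $B_j$ are holomorphic in the interiors, and their difference is $\beta$. The periods and the values at the added points impose only finitely many further conditions. So the range has finite codimension, and is therefore closed.

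Second, the range is dense. By Mergelyan's theorem, the $\xi_j$ alone give a dense subspace of the first factor, without affecting the periods. For a nonzero null vector $n$ we have
$$\operatorname{Re}\big(\mathfrak{so}(4,\mathbb C)\,n\big)=\mathbb R^4,$$
because a real vector orthogonal to this space would be proportional to $n$. Hence continuous functions $\xi$ supported in small arcs of $\Gamma$ produce arbitrary period variations. By Mergelyan approximation with interpolation, so do holomorphic functions vanishing at the added points. This proves surjectivity.

*Gluing.* Choose polynomials $\tilde g_j$ close to $g_j$ on $C_j$. Since $\Phi$ is open at $0$, there are small $\xi,\xi_j$ for which the periods vanish and
$$R_j(-g_j)e^\xi R_j(g_j)e^{-\xi_j}=R_j(\tilde g_j-g_j)\quad\text{on }C_j.$$
Therefore
$$\varphi=e^\xi\partial X\ \text{ on }N,\qquad \varphi=R_j(\tilde g_j)e^{\xi_j}\varphi_j\ \text{ on }B_j$$
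is a well-defined holomorphic null form on $\operatorname{int}Y$ with no real periods.

Let $\tilde X=2\operatorname{Re}\int\varphi$, with constants chosen so that $\tilde X-X$ is small on $N$ in the norm $\|\cdot\|$. Its differential tends to $0$ at infinity, because $\xi$ does. Since $\pi_jR_j=\pi_j$, the map $\pi_j(\tilde X-X)$ is $C^1$-small on $B_j$, however large $\tilde g_j$ is there.

Multiply $\tilde X-X$ by a fixed cutoff supported in $\operatorname{int}Y$, equal to $1$ on a slightly smaller region around the same set, and with gradient $O(1/|x|)$. The result has the form $h+\sum k_j$, where $k_j$ is the cutoff times $\chi(1-\pi_j)(\tilde X-X)$ on $B_j$.

By Lemma 3(a) and (c), $X+h+\sum k_j$ is a configuration. Raising the thresholds adds only the sets $D_j\cap\{r_j\le b\}$ to $L$. For small $h$, these sets and $E$ lie in the interior of the smaller region, where the new map equals $\tilde X$. So we have a state. ∎

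## 6. The inductive step

**Proposition 6.** *Let $X$ be a state, $W$ one of its wedges, and $R,\epsilon>0$. Let $K,K_0\subset M$ be compact, with $K_0\cap G_W=\emptyset$. There is a state $X'$ in which $W$ is replaced by finitely many wedges with thresholds at least $R$, the other wedges and thresholds are unchanged, and:*

1. *$K$ misses $G_{W'}$ for each new wedge $W'$, and for each remaining old wedge for which it did so before.*
2. *$|X'-X|<\epsilon$ on $K_0$.*
3. *$|X'|\ge(1-\epsilon)\min\{|X|,\rho_W\}$ on $M$.*

*Proof.* Write $D,\pi,\rho$ for the data of $W$, let $[p,p']$ be its segment, and put $r=r_W\circ X$. Fix $b>\max\{R,\rho+1\}$ such that $r<b-1$ on $K\cap D$. Declare used all pieces whose $\Omega^+$ meets $D\cap\{r\le b+5\}$.

**Step 1: minimality along the sides of $D$.** Let $\Sigma=\partial D\cap\{r\le b+5\}$. Choose a region $F_0$ around $E$ near which $X$ is minimal, with boundary transverse to $\Sigma$ and free of zeros of $du$. Then $F=F_0\cup\Sigma$ is a region with finitely many arcs attached. Make three changes near the arcs, away from $F_0$.

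* Perturb $u$ slightly so that $du\ne0$ on the arcs.
* Compose $X$ with a $C^0$-small diffeomorphism that fixes $\partial D$ pointwise, with transverse derivative chosen to make $X$ conformal along the arcs.
* Add to $Z$ a term $\kappa n^2\chi(n/\epsilon')$, where $n$ is a transverse coordinate, $\chi$ is a cutoff and $\epsilon'$ is small. Choose the vector function $\kappa$ so that $\Delta Z=0$ on the arcs. This change is $C^1$-small and preserves the $1$-jet along them.

By Lemma 3 we still have a state.

For small $w$, let $f$ be $\Delta Z$ times a cutoff that equals $1$ within distance $2w$ of the arcs and vanishes beyond distance $3w$. Then $\|f\|_{L^4}=O(w^{5/4})$. Apply Lemma 4, with $Y$ a thickening of $F$.

The map $Z+H$ is harmonic on the union of a fixed thickening of $F_0$ and the $2w$-neighbourhood of the arcs. This union retracts onto $F$, so there $\omega=d\tilde u$ for a harmonic function $\tilde u$. Integrating first along $F$ and then transversally, we can arrange that near the arcs
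$$\tilde u-u=O(w^{5/4}),\qquad d(\tilde u-u)=O(w).$$

Cut off $H$ at a fixed scale, and cut off $\tilde u-u$ at scale $w$ near the arcs. This gives a perturbation of norm $O(w^{1/4})$. The new map is minimal on a fixed wide neighbourhood of $E$ containing $F_0$, and within distance $w$ of the arcs. The sides of $D$ depend only on $Z$, so they move by $O(w^{5/4})=o(w)$.

We may therefore assume that $X$ is minimal near $\partial D\cap\{r\le b+4\}$.

**Step 2: subdividing the wedge.** For small $\delta>0$ put
$$\ell_s=(1-s)\ell_p+s\ell_{p'}-\delta s(1-s)v .$$
For $0\le s\le1$, these functionals correspond to a parabolic arc just below $[p,p']$. Put $\tau=1/m$ and $s_j=j\tau$. Inserting the corresponding points and marking the new segments gives a chain, with new wedges
$$W_j=\{\ell_{s_j}<0<\ell_{s_{j+1}}\},\qquad 0\le j<m.$$

Uniformly in $m$, we have
$$(\ell_{s_{j+1}}-\ell_{s_j})/\tau=\ell_{p'}-\ell_p+O(\delta).$$
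Consequently $\pi_{W_j}=\pi+O(\delta)$, and $\overline W_j\subset\{\operatorname{dist}(\cdot,W)\le C\delta|\cdot|\}$. For small $\delta$, the map $X$ thus satisfies (2) for all $W_j$, with a constant independent of $m$.

Outside a cone $\{|\pi(\cdot)|\le C\delta|\cdot|\}$, the function $s\mapsto\ell_s$ is strictly increasing at every point of $\overline W\cup\bigcup\overline W_j$. Hence $\overline W=\bigcup\overline W_j$ outside this cone. By (2), the preimage of the cone lies in a neighbourhood of the vertex of $D$ that shrinks with $\delta$. The same estimate shows that (S2) survives the subdivision.

On the rectangle $\Pi=D\cap\{\rho/2\le r\le b+4\}$ define $\theta\in[0,1]$ by $\ell_\theta Z=0$. For small $\delta$, the functions $(\theta,r)$ are coordinates on $\Pi$, and
$$\mu:=(\partial_s\ell_s)|_{s=\theta}\,Z>0,\qquad d\theta\wedge(\partial_s\ell_s)|_{s=\theta}\,dZ\ne0, \tag{4}$$
since all of this holds for $\delta=0$.

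By Step 1 there is a small $\eta>0$, independent of $\delta$, such that $X$ is minimal near the U-shaped set
$$V_{4\eta}=\Pi\cap\big(\{\theta\le4\eta\}\cup\{\theta\ge1-4\eta\}\cup\{r\le\rho+4\eta\}\big).$$
Now fix $\delta$, small also compared with $\eta$. The integer $m$ will be large.

**Step 3: making the projections harmonic.** The function $\Delta(\ell_sZ)$ is a polynomial in $\theta-s$ with smooth coefficients on $\Pi$. For any smooth function $\kappa$,
$$\Delta\big(\kappa(\theta-s)^k\big)=k(k-1)\kappa|\nabla\theta|^2(\theta-s)^{k-2}+\text{higher powers of }(\theta-s).$$
We can therefore choose $\kappa_2,\dots,\kappa_5$ successively to cancel the powers $0,1,2,3$. These functions vanish near $V_{4\eta}$. Let $\psi(r)$ equal $1$ for $r\le b+3$ and vanish near $b+4$. Then
$$\lambda_s=\ell_sZ+\psi\sum_{k=2}^5\kappa_k(\theta-s)^k$$
satisfies
$$\Delta\lambda_s=O(|\theta-s|^4)\quad\text{for }r\le b+3. \tag{5}$$

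The map $Z\mapsto(s\mapsto\ell_sZ)$ is an isomorphism from $\mathbb R^3$ onto the polynomials of degree at most two. So we may define $Z_j:\Pi\to\mathbb R^3$, for $0\le j\le m$, by
$$\ell_sZ_j=\lambda_s\quad\text{for }s=s_{j-1},s_j,s_{j+1}.$$
Take a partition of unity $\chi_j(\theta)$, with $\chi_j=1$ for $|\theta-s_j|\le\tau/3$ and $\chi_j=0$ for $|\theta-s_j|\ge2\tau/3$. Let $\psi_1(r)$ equal $1$ for $r\le b+2$ and vanish for $r\ge b+3$. Put
$$Z^\sharp=\sum_j\chi_jZ_j,\qquad f=\psi_1\sum_j\chi_j\Delta Z_j .$$
Both $Z^\sharp-Z$ and $f$ are supported in a fixed compact subset $K_1$ of $\operatorname{int}\Pi\setminus V_{4\eta}$. Quadratic interpolation at spacing $\tau$ loses a factor $\tau^{-2}$, so (5) gives $f=O(\tau^2)$.

Call $\{s_j-\tau/3\le\theta\le s_{j+1}+\tau/3\}$ the $j$-th *band*. Only $\chi_j$ and $\chi_{j+1}$ are nonzero there. Thus, on this band and for $s=s_j,s_{j+1}$,
$$\ell_sZ^\sharp=\lambda_s,\qquad \ell_sf=\psi_1\Delta\lambda_s. \tag{6}$$

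Apply Lemma 4 to $X$ and $f$. Take for $F$ a thin region around $E\cup V_{4\eta}$, and for $Y$ a thickening of $F\cup\Pi$. Since $F\cap\Pi$ is U-shaped, $Y$ retracts onto $F$. Neither set depends on $m$.

Integrating $\omega$ and using fixed cutoffs, we obtain a perturbation $h$ with $\|h\|=O(\tau^2)$. Its $Z$-component equals $H$ near $\Pi$, and $X+h$ is minimal on a fixed wide neighbourhood of $E\cup V_{4\eta}$. By the uniformity in Step 2, $X+h$ is a configuration for the subdivided chain when $m$ is large.

Define
$$X^*=(Z^*,u^*)=X+h+(Z^\sharp-Z,0).$$
For $r<b+2$, two properties hold:

* $\pi_{W_j}X^*$ is harmonic on the $j$-th band, by (6).
* $Z^*$ is harmonic for $|\theta-s_j|<\tau/3$, since there $Z^\sharp=Z_j$ and $f=\Delta Z_j$.

We check that $X^*$ is a configuration. On the $j$-th band, for $s=s_j,s_{j+1}$, formula (6) gives
$$\ell_sZ^*=\mu(s-\theta)+O(\tau^2),\qquad d(\ell_sZ^*)=-\mu\,d\theta+O(\tau),$$
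$$d\Big(\frac{\ell_{s_{j+1}}-\ell_{s_j}}{\tau}Z^*\Big)=(\partial_s\ell_s)|_{s=\theta}\,dZ-2\psi\kappa_2\,d\theta+O(\tau).$$
By (4), $\pi_{W_j}X^*$ has rank two on the band.

Moreover, $\ell_{s_j}Z^*$ vanishes there along a single curve $\sigma_j$, given by $\theta=s_j+O(\tau^2)$. The closed strip between $\sigma_j$ and $\sigma_{j+1}$ is mapped into $\overline W_j$, and on it
$$r_{W_j}\circ X^*=r+O(\delta)+O(\tau)>0. \tag{7}$$
These strips cover $K_1$. By (W1), a point of $K_1$ is mapped into $\overline W_j$ only if it lies in the $j$-th closed strip, and it is never mapped into the closure of a remaining old wedge. Lemma 3(c) now applies.

Give the new wedges the threshold $a=\rho+\eta$. Off $K_1$ we have $X^*=X+h$, and $r_{W_j}=r_W(1+O(\delta))$ along the image of $D\cap\{r\ge\rho/2\}$. Together with (7) and Step 2, this shows that the subdivision enlarges $E$ only near $D\cap\{r\le\rho+2\eta\}$, where $X^*$ is minimal. So $X^*$ is a state.

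**Step 4: minimality along the new sides.** Let $0<j<m$. The quadratic differential $\partial Z^*\cdot\partial Z^*$ is holomorphic on the strip $|\theta-s_j|<\tau/3$, $\rho/2<r<b+2$. It is not identically zero, since it equals $-(\partial u^*)^2$ near the bottom.

Add a small generic constant to $Z^*$ on a wide neighbourhood of $E\cup\Pi$, and cut it off outside. This moves the curves $\sigma_j$ without changing these quadratic differentials. We may thus assume that they have no zeros on $\sigma_j\cap\{\rho\le r\le b+\frac32\}$.

Continue the square root $\partial u^*$ from the bottom along each of these arcs, and integrate. On a thin simply connected neighbourhood of the arc, this gives a harmonic function that completes $Z^*$ to a conformal map. It agrees with $u^*$ for $r\le\rho+3\eta$. Use a cutoff to replace $u^*$ by this function near the arc.

No projection $\pi_{W'}X^*$ changes. By Lemma 3(c) we obtain a state that is minimal near all the sets $\partial D_{W_j}\cap\{r_{W_j}\circ X^*\le b+1\}$.

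**Step 5: filling.** Lemma 5 now gives a state $X'$ in which the new thresholds equal $b$.

It remains to verify (1)–(3). The reparametrization in Step 1 and all perturbations can be taken as small as we wish. They alter $|X|$ by a factor close to $1$, since $|X(x)|\ge c|x|$ on sets of finite type.

The only other changes are $Z^\sharp-Z$, the replacement in Step 4, and the maps $k_j$ of Lemma 5. They are supported arbitrarily near the original $G_W$, hence away from $K_0$. This gives (2).

They send the affected points into the new closed wedges, with $r_{W_j}>\rho$, and away from the remaining old closed wedges. This gives (3). By compactness and (W2), it also gives (1) for the old wedges. For the new wedges, (1) follows from (7) and the choice of $b$. ∎

## 7. Proof of the theorem

We construct states $X_n$ and compact sets $K_n$ such that all thresholds of $X_n$ are at least $n$, and $K_n$ misses all its sets $G_W$. Then $X_n$ is conformal and harmonic near $K_n$. Let $X_1$ be the model and $K_1=\emptyset$.

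Given $X_n$ and $K_n$, choose a compact set $K_{n+1}$ whose interior contains $K_n$, the $n$-th set of a fixed exhaustion of $M$, and the compact set $\{|X_n|\le n\}$.

Only finitely many wedges have threshold less than $n+1$ or have $G_W\cap K_{n+1}\ne\emptyset$. Apply Proposition 6 to them in turn, with $R=n+1$, $K=K_{n+1}$ and $K_0=K_n$. If the errors are small, $K_n$ continues to miss the sets $G_W$ of the wedges not yet treated. For any prescribed $\epsilon_n>0$ we obtain $X_{n+1}$ with
$$|X_{n+1}-X_n|<\epsilon_n\ \text{ on }K_n,\qquad |X_{n+1}|\ge(1-2^{-n-1})\min\{|X_n|,n\}\ \text{ on }M. \tag{8}$$

Choose $\epsilon_n\le\epsilon_{n-1}/2$ so small that every harmonic map on $\operatorname{int}K_n$ within $2\epsilon_n$ of $X_n$ is an injective immersion on $K_{n-1}$. This is possible by the interior gradient estimate, because $X_n$ is an embedding.

The maps $X_n$ converge locally uniformly, with all derivatives, to a conformal harmonic map $X:M\to\mathbb R^4$. By the choice of the $\epsilon_n$, it is an injective immersion. Outside $K_{n+1}$ we have $|X_n|>n$, so (8) gives
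$$|X|\ge n\prod_{k\ge n}(1-2^{-k-1})\ge n/2\quad\text{on }M\setminus K_{n+1}.$$
Thus $X$ is proper, and hence a proper conformal minimal embedding. ∎
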